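# Markman's operators on Chow motives, and a Gaussian formula for moduli of sheaves on K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Markman attached to every isometry of Mukai lattices an isomorphism between the cohomology rings of the corresponding moduli spaces of sheaves on K3 surfaces. We prove that, for every rational Hodge isometry, his formula gives an isomorphism of Chow motives compatible with the intersection product. In particular, every such moduli space has the same Chow motive and Chow ring as a Hilbert scheme of points. The proof rests on a closed Gaussian formula for all descendent integrals, valid in Chow groups.

## 1. Introduction

We work over $\mathbb C$. Chow groups and motives have rational coefficients. Let $S$ be a projective K3 surface and $v$ a primitive algebraic Mukai vector with $v^2=2n-2\ge-2$. A *moduli space* means $M=M_\sigma(v)$, where $\sigma$ is a $v$-generic point of Bridgeland's component $\operatorname{Stab}^\dagger(S)$. It is a smooth projective variety of dimension $2n$ [BM]. Moduli spaces of Gieseker stable sheaves for generic polarizations are of this form.

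Markman's main theorem [Ma3, Theorem 1.2] associates to an integral isometry $g$ of Mukai lattices, with $g(v)=v'$, a ring isomorphism $\gamma_g:H^*(M)\to H^*(M')$. It is given by the middle Chern class of a relative Ext class. It is functorial in $g$, preserves Chern classes, and is characterized by its compatibility with universal classes. These operators yield his monodromy representation.

**Previous results.**

- In cohomology, the operators extend to complex isometries. This reduces descendent integrals on $M$ to integrals on $S^{[n]}$ ([Ma3, §4], Oberdieck [Ob]).
- Birational hyper-Kähler varieties have isomorphic Chow motives as algebra objects (Rieß [Ri]). So do isogenous K3 surfaces, and their Hilbert schemes (Huybrechts [Hu], Fu–Vial [FV]).
- The motive of $M$ lies in the tensor category generated by the motive of $S$ (Bülles [Bü]).
- The strongest comparison I know is due to Maulik, Shen and Yin [MSY, Theorems 0.7 and 0.8]. Moduli spaces of equal dimension on $S$ have isomorphic *homological* motives as algebra objects. They lift this to Chow motives when $S$ has *Picard rank one*, *assuming* the Franchetta conjecture for the $3n$-th power of the universal K3 surface.

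**New results.** Theorem A below lifts Markman's operators to Chow motives for all rational Hodge isometries. It is unconditional and holds in every Picard rank. Theorem B evaluates all descendent integrals in closed form, with values in Chow groups. They have the following consequences.

**Corollary C.** *Let $M$ be a moduli space of dimension $2n\geq2$ on $S$.*

1. *There is an isomorphism $h(M)\cong h(S^{[n]})$ of Frobenius algebra objects in Chow motives. It induces a graded ring isomorphism $\mathrm{CH}(M)\cong \mathrm{CH}(S^{[n]})$ preserving Chern classes.*
2. *Let $M'$ be a moduli space of dimension $2n$ on a K3 surface $S'$. Then $h(M)\cong h(M')$ as Frobenius algebra objects if and only if $H^2(M,\mathbb Q)$ and $H^2(M',\mathbb Q)$ are Hodge isometric.*
3. *(Multiplicative Orlov conjecture, [MSY, Conjecture 0.2].) If a projective variety $X$ of $K3^{[n]}$-type is derived equivalent to a moduli space of stable sheaves $M$, then $h(X)\cong h(M)$ as algebra objects.*
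4. *$M$ has a multiplicative Chow–Künneth decomposition. It satisfies Beauville's weak splitting conjecture: the subring of $\mathrm{CH}(M)$ generated by divisors injects into cohomology.*
5. *The product identities conjectured by Barros, Flapan, Marian and Silversmith [BFMS, Conjecture 1] hold for $M$. Hence O'Grady's modified diagonal vanishes on $M^{2n+1}$.*

Following [FV], an isomorphism of Frobenius algebra objects is an invertible correspondence of degree zero that carries the diagonal to the diagonal and the small diagonal to the small diagonal.

**Method and credit.** We show that the Gaussian formula and the geometric integrals satisfy the same recursion. For Hilbert schemes we use the induction of [EGL]. We lower the rank, in the spirit of Mochizuki [Mo], by the Brill–Noether correspondences of Markman [Ma1], Yoshioka and Nakajima. Correction terms vanish by the two-cosection principle for reduced classes (compare [KL, Jo]). We implement that principle through Halpern-Leistner's non-abelian localization [HL3], which was also used for wall-crossing in [KM]. The Gaussian law resembles the one in Kerov's central limit theorem.

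## 2. Statements

### 2.1. The Mukai motive

Let $o\in \mathrm{CH}^2(S)$ be the Beauville–Voisin class. We regard the algebraic Mukai lattice as $N=\mathbb Z\oplus \mathrm{NS}(S)\oplus\mathbb Zo\subset \mathrm{CH}(S)$.

For a smooth projective variety $T$, put $V(T)=\mathrm{CH}(T\times S)$, and let $p$ be the projection to $T$. Then
$$V(T)=\mathrm{CH}(T)\cdot1\ \oplus\ V_2(T)\ \oplus\ \mathrm{CH}(T)\cdot o,\qquad V_2(T)=\{x: p_*x=p_*(xo)=0\}.$$
The decomposition of the small diagonal [BV] gives
$$x\,o=0,\qquad xy=p_*(xy)\,o\qquad(x,y\in V_2(T)).\tag{1}$$

Let $x\mapsto x^\vee$ change the sign of the $V_2$-component, and put $\chi(x,y)=p_*(x^\vee y)$. This form is symmetric and $\mathrm{CH}(T)$-bilinear. On $N$ it is minus the Mukai pairing.

Give *weight* $k$ to $\mathrm{CH}^k(T)\cdot 1$, to $V_2(T)\cap \mathrm{CH}^{k+1}(T\times S)$, and to $\mathrm{CH}^k(T)\cdot o$. By (1), weight is a ring grading. For $E\in D^b(T\times S)$ write
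$$\mathrm{ch}(E)(1+o)=\sum_{k\ge0}u_k(E)/k!,\qquad u_k(E)\text{ of weight }k.$$
We identify a sequence $u=(u_k)$ with $\sum u_k/k!$, so that $(ue^\lambda)_k=\sum_j\binom kj\lambda^{k-j}u_j$. Throughout, $\mathrm{RHom}$ is taken along $S$. By Grothendieck–Riemann–Roch,
$$\mathrm{ch}\,\mathrm{RHom}(E,F)=\sum_{i,j}\frac{(-1)^i}{i!\,j!}\chi(u_i(E),u_j(F)).\tag{2}$$

A *motivic isometry* from $S$ to $S'$ is a correspondence inducing weight-preserving bijective isometries $V_S(T)\to V_{S'}(T)$ for all $T$. Examples are $-1$ and multiplication by $e^D$ for a divisor $D$ on $S$.

**Lemma 1.** *Every Hodge isometry $\widetilde H(S,\mathbb Q)\to\widetilde H(S',\mathbb Q)$ lifts to a motivic isometry.*

*Proof.* We have an orthogonal decomposition $V(T)=(N\otimes \mathrm{CH}(T))\oplus V_{\rm tr}(T)$, where $V_{\rm tr}$ comes from the transcendental motive. The lift on the first summand is evident.

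By Witt's theorem, the isometry on transcendental cohomology extends to a Hodge isometry of $H^2$. By [Hu], it is therefore induced by a chain of twisted Fourier–Mukai equivalences. By the proof of [FV, Theorem 1], each of these induces an isomorphism of transcendental motives whose inverse is its transpose. Their composite is the lift on $V_{\rm tr}$. ∎

### 2.2. Markman's class

A universal family $\mathcal E$ exists over a Brauer–Severi variety above $M$. Choose $a\in N_{\mathbb Q}$ with $\chi(a,v)=1$. The *normalization*
$$\bar u=u\,e^{-\chi(a,u_1)}$$
of $u=u(\mathcal E)$ descends to $M\times S$ (compare [Ma3, §3.1]). A *universal class* is any class $\bar ue^\ell$ with $\ell\in \mathrm{CH}^1(M)$.

Let $C_k(u,u')$ be the $k$-th Chern class corresponding to the Chern character $-\sum(-1)^i\chi(u_i,u'_j)/(i!j!)$. For $n\geq1$, Markman's diagonal theorem states that on $M\times M$
$$C_{2n}(u^{(1)},u^{(2)})=[\Delta_M],\qquad C_{2n-1}(u^{(1)},u^{(2)})=0,\tag{3}$$
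where superscripts indicate the factor. See [Ma2] and [Ma3, §3.3], and [MZ] for Bridgeland stable objects.

**Theorem A.** *Let $M,M'$ be moduli spaces of dimension $2n\ge2$ on $S,S'$, with Mukai vectors $v,v'$ and universal classes $u,u'$. Let $g$ be a motivic isometry with $g(v)=v'$. Put*
$$\gamma_g=C_{2n}(gu,u')\in \mathrm{CH}^{2n}(M\times M').$$

1. *The cycle $\gamma_g$ is independent of the universal classes. It is an isomorphism $h(M)\to h(M')$ of Frobenius algebra objects.*
2. *It is the unique isomorphism of algebra objects that carries $gu$ to a universal class of $M'$.*
3. *We have $\gamma_f\circ\gamma_g=\gamma_{fg}$ and $\gamma_g^{-1}={}^t\gamma_g=\gamma_{g^{-1}}$.*
4. *It carries $c_k(M)$ to $c_k(M')$ in the Chow ring.*

### 2.3. The Gaussian formula

Now regard $u$ as a variable with $u_0=v$. Let $\mathbb D_T(v)$ be the symmetric $\mathrm{CH}(T)$-algebra on symbols $\chi(x,u_k)$, for $k\geq1$, which are $\mathrm{CH}(T)$-linear in $x\in V(T)$. Give $\chi(x,u_k)$ *degree* $k$, and give $\mathrm{CH}(T)$ degree $0$.

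Call $\alpha\in\mathbb D_T(v)$ *invariant* if $\alpha(ue^\lambda)=\alpha(u)$ for an indeterminate $\lambda$. The map $\alpha(u)\mapsto\alpha(\bar u)$ is a graded ring projection onto the invariants. An invariant $\alpha$ defines a class on $T\times M$ that is independent of the universal class. Its pushforward is written $\int_M\alpha\in \mathrm{CH}(T)$.

For $X=\sum x_kt^k\in V(T)[t]$, put $\langle X,u\rangle=\sum\chi(x_k,u_k)$. Define $X_m$ by
$$X(y+y^{-1})=X_0+\sum_{m\ge1}X_m(y^m+y^{-m}).$$
Let $G_v:\mathbb D_T(v)\to \mathrm{CH}(T)$ be the Gaussian functional determined, order by order in $X$, by
$$G_v\big(e^{\langle X,u\rangle}\big)=\exp\Big(\chi(v,X_0)+\tfrac12\sum_{m\ge1}m\,\chi(X_m,X_m)\Big).\tag{4}$$
Thus $G_v$ is given by Wick's rule, with mean $\chi(v,X_0)$ and covariance $\sum m\,\chi(X_m,Y_m)$. Put
$$I_v(\alpha)=(-1)^nG_v(\alpha_{2n}),$$
where $\alpha_{2n}$ is the component of degree $2n$. Since $I_v$ depends only on $\chi$ and $v$, it is compatible with motivic isometries.

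**Theorem B.** *For every moduli space $M=M_\sigma(v)$, every smooth projective $T$, and every invariant $\alpha\in\mathbb D_T(v)$,*
$$\int_M\alpha=I_v(\alpha)\quad\text{in }\mathrm{CH}(T).$$

For example, when $x\perp v$ we recover Fujiki's relation $\int_M\chi(x,u_1)^{2n}=(2n-1)!!\,(x^2)^n$. When $n=2$, the cohomology class $\mathrm{ch}_2(T_M)=\chi(u_1,u_1)-\chi(v,u_2)$ has mean $28$ and variance $44$. This gives the known value $\int c_2^2=28^2+44=828$.

## 3. A reflection identity

Let $v=v'+b$ in $N$. Put $\kappa=\chi(b,b)$ and $v'^2=2n'-2$, so that
$$n'=n+\chi(b,v)-\kappa/2.\tag{5}$$
Let $\tau\in V(T)$ be orthogonal to $b$ and $v$. We assume that **either** $\kappa=2$ and $\tau=0$, **or** $\kappa=0$.

Introduce variables $z,\varepsilon$ of degree $1$, with $\varepsilon^2=0$. Put
$$s(z)_k=z^kb+kz^{k-1}\varepsilon\tau,$$
$$K(z,u)=z^{\chi(b,u_0)}\exp\Big(-\sum_{k\ge1}\frac{\chi(b,u_k)}{kz^k}+\varepsilon\sum_{k\ge1}\frac{\chi(\tau,u_k)}{z^{k+1}}\Big).$$

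Write $\operatorname{Res}$ for the coefficient of $z^{-1}$. Call $\varphi\in\mathbb D_T(v)[z,\varepsilon]$ *invariant* if $\varphi(z+\lambda,ue^\lambda)=\varphi(z,u)$. The series $K$ has the same invariance, and $\operatorname{Res}$ is unchanged by translating $z$. So, for functionals $J_v,J_{v'}$ on invariants and for invariant $\varphi$, we may consider the identity
$$(-1)^{\chi(b,v)+1}J_v\Big(\operatorname{Res}\frac{\varphi(z,u)}{K(z,u)}\Big)=J_{v'}\Big(\operatorname{Res}\ \varphi(z,u+s(z))\,K(z,u)\Big).\tag{R}$$

**Proposition 2.** *The functionals $I_v,I_{v'}$ satisfy* (R).

*Proof.* We first compute with $G_v$ and $G_{v'}$, for arbitrary $\varphi$. It suffices to take $\varphi=z^je^{\langle X,u\rangle}$, order by order in $X$.

Put $z=w+w^{-1}$, with $w$ near $0$, and $t=y+y^{-1}$. Then
$$\log(z-t)=-\log w-\sum_{m\ge1}\frac{w^m}{m}(y^m+y^{-m}).$$
For a function $f$ of $z$, put $\mathcal Df=fb+\varepsilon\frac{df}{dz}\tau$. We have $\log K=\langle\mathcal D\log(z-t),u\rangle$ and $\chi(\mathcal Df,\mathcal Df)=\kappa f^2$. Formula (4) therefore gives
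$$G_v\big(e^{\langle X,u\rangle}K^{-1}\big)=\Psi(w):=G_v\big(e^{\langle X,u\rangle}\big)\,w^{\chi(b,v)}(1-w^2)^{-\kappa/2}\exp\sum_{m\ge1}\chi(X_m,\mathcal Dw^m).$$
Moreover,
$$\langle X,s(z)\rangle=\chi(X_0,b)+\sum_{m\ge1}\chi\big(X_m,\mathcal D(w^m+w^{-m})\big).$$
Applying (4) again, we obtain
$$\begin{aligned}G_{v'}\big(e^{\langle X,u+s(z)\rangle}K\big)&=G_v\big(e^{\langle X,u\rangle}\big)\,w^{\kappa-\chi(b,v)}(1-w^2)^{-\kappa/2}\exp\sum_{m\ge1}\chi(X_m,\mathcal Dw^{-m})\\&=(-1)^{\kappa/2}\,\Psi(w^{-1}).\end{aligned}$$

At each order in $X$, the function $\Psi$ is rational in $w$, with poles only at $0,\infty,\pm1$. The poles at $\pm1$ are at most simple. If $\kappa=2$, they come from $(1-w^2)^{-1}$. If $\kappa=0$, they come from $d/dz=(1-w^{-2})^{-1}d/dw$, which occurs at most once because $\varepsilon^2=0$.

The map $w\mapsto z$ is ramified at $\pm1$, so $\Psi(w)+\Psi(w^{-1})$ is a polynomial in $z$. Hence
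$$\operatorname{Res}z^j\Psi(w^{-1})=-\operatorname{Res}z^j\Psi(w).$$
By (5), this proves (R) for $(-1)^nG_v$ and $(-1)^{n'}G_{v'}$.

Finally, let $\varphi$ be homogeneous of degree $d$. The two residues in (R) have degrees $d+1-\chi(b,v)$ and $d+1+\chi(b,v')$. Their difference is $2n'-2n$. So the coefficient of $\varepsilon^i$ has degree $2n$ on the left exactly when it has degree $2n'$ on the right. ∎

Geometrically, (R) will come from a space that is a projectivization in two ways. Let $W=[W^0\to W^1]$ be a complex of vector bundles. Let $\pi:\mathbb P(W)\to B$ parametrize lines in its kernel. It is the derived zero locus of a section of $W^1(1)$ on the bundle of lines $\mathbb P(W^0)$. With $h=c_1(\mathcal O(1))$, the projective bundle formula gives
$$\pi_*\big(f(h)\cap[\mathbb P(W)]^{\rm vir}\big)=[h^{-1}]\,\frac{f(h)}{\mathsf c(h,W)},\tag{6}$$
where
$$\mathsf c(h,W)=h^{\operatorname{rk}W}\exp\sum_{k\ge1}(-1)^{k-1}(k-1)!\,\frac{\mathrm{ch}_k(W)}{h^k}.$$

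## 4. Hilbert schemes

**Proposition 3.** *The formula of Theorem B holds for $S^{[n]}$ with its universal ideal sheaf.*

*Proof.* The case $n=0$ is trivial. Assume the formula for $S^{[n]}$. Put $v=(1,0,1-n)$, $b=o$ and $v'=(1,0,-n)$, and let $\tau\in V_2(T)$.

*Step 1: the integrals over $S^{[n]}$ and $S^{[n+1]}$ satisfy* (R).

The nested Hilbert scheme $S^{[n,n+1]}$ is smooth of dimension $2n+2$. It carries a universal sequence
$$0\to\mathcal I'\to\mathcal I\to\mathcal N\otimes\mathcal O_x\to0,$$
where $x$ is the residual point and $\mathcal N$ is a line bundle. It has two standard descriptions as a zero locus of the expected dimension [EGL, Le]:

- it is $\mathbb P(\mathrm{RHom}(\mathcal I,\mathcal O_x))$ over $S^{[n]}\times S$, with $\mathcal O(1)=\mathcal N$;
- it is $\mathbb P(\mathrm{RHom}(\mathcal O_x,\mathcal I')[1])$ over $S^{[n+1]}\times S$, with $\mathcal O(-1)=\mathcal N$.

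Put $z=c_1(\mathcal N)$. We integrate $\varphi(z,u(\mathcal I))\cdot x^*(o+\varepsilon\tau)$ using both descriptions.

By (1), for every $B$ over $T$ the map
$$\Phi:\mathrm{CH}(B\times S)\to \mathrm{CH}(B)[\varepsilon],\qquad c\mapsto p_*\big((o+\varepsilon\tau)c\big)$$
is a ring homomorphism. Here $S$ is the copy parametrizing $x$. On $S\times S$ we have
$$\mathrm{ch}(\mathcal O_\Delta)(1+o_2)=o_2+(\Delta-o_1-o_2)+o_1(1-o_2),$$
and the three terms have weights $0,1,2$. Hence, for $y\in V(B)$, the map $\Phi$ sends $\chi(y,u_k(\mathcal O_x))$ to $\chi(y,o)$ if $k=0$, to $\varepsilon\chi(y,\tau)$ if $k=1$, and to $0$ if $k\ge2$.

Thus $\Phi$ replaces $u(\mathcal O_x)e^z$ by $s(z)$. By (2), it replaces $\mathsf c(z,\mathrm{RHom}(\mathcal I,\mathcal O_x))$ by $K(z,u(\mathcal I))$. So (6), applied to the first description, gives the left side of (R), whose sign is positive since $\chi(o,v)=1$.

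In the second description $h=-z$, and $\Phi$ replaces $1/\mathsf c(h,W)$ by $-K(z,u(\mathcal I'))$. Since $[h^{-1}]=-[z^{-1}]$, we get the right side of (R).

*Step 2: reduction to numbers.*

Let $\delta=\int_{S^{[n+1]}}-I_{v'}$. Normalize with $a=o$, and put $\lambda=\chi(o,u_1)$. Adding $s(z)$ to $u$ does not change $\lambda$.

For an invariant $\alpha\in\mathbb D_T(v')$ and $j\geq0$, take $\varphi=(z-\lambda)^j\alpha(u-s(z))$. Step 1, Proposition 2 and the induction hypothesis give
$$\delta\big(\alpha\cdot\operatorname{Res}z^jK(z,\bar u)\big)=0,$$
where
$$K(z,\bar u)=z\exp\Big(-\sum_{k\ge2}\frac{\chi(o,\bar u_k)}{kz^k}\Big)\Big(1+\varepsilon\sum_{k\ge1}\frac{\chi(\tau,\bar u_k)}{z^{k+1}}\Big).$$
The $\varepsilon^0$-coefficients of these residues generate the same ideal as the $\chi(o,\bar u_k)$, $k\geq 2$. Modulo that ideal, their $\varepsilon$-coefficients are the $\chi(\tau,\bar u_k)$, $k\ge1$. Also $\chi(o,\bar u_1)=0$.

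Hence $\delta$ vanishes on the ideal generated by all $\chi(o,\bar u_k)$ and $\chi(\tau,\bar u_k)$, for $k\ge1$ and $\tau\in V_2(T)$. It remains to treat monomials in the $\chi(1,\bar u_k)$. These are defined over $T=\mathrm{pt}$, so their integrals are numbers.

*Step 3: the remaining numbers.*

Suppose $n+1=1$. Only degree $2$ matters. The integrals of $\chi(1,\bar u_1)^2$ and $\chi(1,\bar u_2)$ over $S$ are $0$ and $2$, by the formula for $\mathrm{ch}(\mathcal O_\Delta)$. Formula (4) gives the same values for $I_{v'}$, because $\chi(1,\bar u_2)=\chi(1,u_2)-2\lambda\chi(1,u_1)$.

Suppose $n+1\ge2$. Let $\delta^H$ be the analogue of $\delta$ on invariant polynomials in the $\chi(x,u_k)$ with $x\in H^*(S,\mathbb C)$. Apply Step 2 with $T$ a power of $S$ and with components of diagonals as insertions, and take Künneth components. This shows that $\delta^H$ vanishes on the ideal generated by the $\chi(x,\bar u_k)$ with $x\in H^2\oplus H^4$ and $k\ge1$.

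Markman's cohomological operators preserve universal classes and the top Chern class [Ma3, Theorem 1.2]. So $\delta^H$ is invariant under the stabilizer of $v'$ in the isometry group of the Mukai lattice. By Zariski density [Ma3, Lemma 4.11], it is invariant under $O(v'^\perp\otimes\mathbb C)$. The same is therefore true of the largest ideal $\mathfrak j$ on which $\delta^H$ vanishes.

The ideal $\mathfrak j$ contains $\chi(x,u_1)$ for $x\in H^2$. By irreducibility it contains $\chi(x,u_1)$ for all $x\perp v'$. In particular it contains $\chi(go-o,u_1)$ for every $g$ in the group. Thus, modulo $\mathfrak j$, the element $g$ sends $\chi(x,\bar u_k)$ to $\chi(gx,\bar u_k)$.

The translates of $H^2\oplus H^4$ span $H^*(S,\mathbb C)$, since their span contains $v'^\perp$ and $o\notin v'^\perp$. So $\mathfrak j$ contains every invariant of positive degree. Since $\delta^H(1)=0$, we get $\delta^H=0$. ∎

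## 5. Reduced wall-crossing

### 5.1. Results used

**(F1) Central charges** [Br, §8]. Let $\mathcal P^+$ be the distinguished component of the set of central charges whose real and imaginary parts span a positive plane in $N_{\mathbb R}$. Then $\operatorname{Stab}^\dagger(S)$ is a connected covering of the complement, in $\mathcal P^+$, of the loci $Z(\delta)=0$ with $\delta^2=-2$. Locally uniformly on $\mathcal P^+$, only finitely many $\delta\in N$ with $\delta^2\ge-2$ have $|Z(\delta)|$ below a given bound. Classes of stable objects satisfy $\delta^2\ge-2$.

**(F2) Harder–Narasimhan strata** ([Br, §9], [To], [HL1, §6], [AHH, §7]). Fix $\sigma_0\in\operatorname{Stab}^\dagger(S)$ and a phase of $Z_0(v)$. Let $\mathcal A$ be the abelian category of $\sigma_0$-semistable objects of that phase. Its objects of class $v$ form a stack $\mathfrak M_0(v)$ of finite type.

Let $\sigma$ be sufficiently close to $\sigma_0$, with rational central charge. Then the stack $\mathfrak M_\sigma(v)$ of $\sigma$-semistable objects is open in $\mathfrak M_0(v)$. The $\sigma$-Harder–Narasimhan filtrations of objects of $\mathfrak M_0(v)$ lie in $\mathcal A$ and define a finite $\Theta$-stratification. Its centres are products $\prod_i\mathfrak M_\sigma(v_i)$, which have proper good moduli spaces. A $\Theta$-stratification induces one on any derived enhancement [HL2, §1.2].

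**(F3) The reduced structure** [STV, §§3–4]. The derived stack $\mathfrak M$ of nonzero objects of $D^b(S)$ without negative self-Exts has tangent complex $\mathrm{RHom}(E,E)[1]$. It is quasi-smooth by Serre duality. There is a determinant map
$$\mathfrak M\to\mathbb R\mathrm{Pic}(S)\cong\mathrm{Pic}(S)\times\mathsf D,\qquad \mathsf D=\operatorname{Spec}(\mathbb C\oplus\mathbb C[1]),$$
where $\mathrm{Pic}(S)$ is the classical Picard stack. On obstruction spaces it induces the trace $\mathrm{Ext}^2(E,E)\to H^2(\mathcal O_S)$. This is surjective, being dual to $1\mapsto\mathrm{id}_E$.

For $\mathfrak X\to\mathfrak M$, put
$$\mathfrak X^{\rm red}=\mathfrak X\times_{\mathbb R\mathrm{Pic}(S)}\mathrm{Pic}(S)=\mathfrak X\times_{\mathsf D}\mathrm{pt}.$$
Then $\mathfrak M^{\rm red}$ is quasi-smooth and has the same classical truncation as $\mathfrak M$. For primitive $v$ and generic $\sigma$, the stack $\mathfrak M_\sigma(v)^{\rm red}$ is smooth and is a $\mathbb G_m$-gerbe over $M_\sigma(v)$.

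**(F4) Non-abelian localization** ([HL3, Theorem 1.1], in the quasi-smooth case, with base $T$). Let $\mathfrak X$ be a quasi-smooth derived stack of finite type with affine diagonal. Suppose it has a finite $\Theta$-stratification whose semistable locus and unstable centres $\mathfrak Z_j$ have proper good moduli spaces. For a perfect complex $\beta$ on $\mathfrak X\times T$, the direct image on $T$ is bounded and coherent. Its class $\chi_T(\mathfrak X,\beta)\in K_0(T)$ satisfies
$$\chi_T(\mathfrak X,\beta)=\chi_T(\mathfrak X^{\rm ss},\beta)+\sum_j\chi_T(\mathfrak Z_j,\beta_j).$$
Here $\beta_j$ is a perfect complex: it is the invariant part, for the $\mathbb G_m$ defining the stratum, of $\beta$ times the inverse Euler class of the normal complex. The tangent complex of $\mathfrak Z_j$ is the invariant part of that of $\mathfrak X$.

### 5.2. The corrections vanish

**Proposition 4.** *In the setting of* (F2), *let $\mathfrak U\subset\mathfrak M_0(v)$ be an open union of strata containing $\mathfrak M_\sigma(v)$. For every perfect complex $\beta$ on $\mathfrak U^{\rm red}\times T$,*
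$$\chi_T(\mathfrak U^{\rm red},\beta)=\chi_T(\mathfrak M_\sigma(v)^{\rm red},\beta).$$

*Proof.* An unstable centre $\mathfrak Z$ of $\mathfrak U^{\rm red}$ parametrizes graded objects $E_1\oplus\dots\oplus E_l$ with $l\ge2$ nonzero summands. It is quasi-smooth, with obstruction space
$$\ker\Big(\bigoplus_i\mathrm{Ext}^2(E_i,E_i)\xrightarrow{\ \sum\mathrm{tr}\ }H^2(\mathcal O_S)\Big).$$

The determinant of $E_1$ defines a map $\mathfrak Z\to\mathsf D$. It is surjective on obstruction spaces, because $l\geq2$ and each trace is surjective. So its fibre $i:\mathfrak Z'\to\mathfrak Z$ is quasi-smooth, with the same truncation as $\mathfrak Z$. In particular $\mathcal O_{\mathfrak Z'}$ is bounded, and $\chi_T(\mathfrak Z',-)$ is defined on perfect complexes.

Pulling back the triangle $\mathbb C[1]\to\mathcal O_{\mathsf D}\to\mathbb C$ gives a triangle
$$i_*\mathcal O_{\mathfrak Z'}[1]\to\mathcal O_{\mathfrak Z}\to i_*\mathcal O_{\mathfrak Z'}.$$
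The outer terms cancel in $K_0(T)$, so $\chi_T(\mathfrak Z,-)$ vanishes on all perfect complexes. Now apply (F4). ∎

The next lemma converts such identities into identities in Chow groups.

**Lemma 5.** *Let $Y_1,Y_2$ be projective quasi-smooth derived schemes. Let $R\subset K^0(Y_1\times T)\times K^0(Y_2\times T)$ be a subring that is closed under exterior powers and contains the pair of tangent classes. Suppose $\chi_T(Y_1,\beta)=\chi_T(Y_2,\beta)$ for all $\beta\in R$. Then every polynomial $\varphi$ in the classes $\mathrm{ch}_k(\beta)$, $\beta\in R$, has the same integral in $\mathrm{CH}(T)$ over $[Y_1]^{\rm vir}$ and $[Y_2]^{\rm vir}$.*

*Proof.* The ring $R$ is closed under the Adams operations, and $\mathrm{ch}(\psi^m\beta)=\sum m^k\mathrm{ch}_k(\beta)$. Inverting a Vandermonde matrix shows that $\mathrm{ch}(R\otimes\mathbb Q)$ contains every $\mathrm{ch}_k(\beta)$, and hence every polynomial in these classes. Choose $\beta\in R\otimes\mathbb Q$ with $\mathrm{ch}(\beta)=\varphi\cdot\mathrm{td}(T_{Y_i})^{-1}$ for both $i$. Virtual Grothendieck–Riemann–Roch [FG] gives $\mathrm{ch}\,\chi_T(Y_i,\beta)=\int_{[Y_i]^{\rm vir}}\varphi$. ∎

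**Proposition 6.** *The functional $\int_{M_\sigma(v)}$ on invariants is independent of the generic stability condition $\sigma$.*

*Proof.* Since $\operatorname{Stab}^\dagger(S)$ is connected, it suffices to compare two rational generic points $\sigma_1,\sigma_2$ close to an arbitrary $\sigma_0$. Put $Y_i=M_{\sigma_i}(v)$.

Perfect complexes on $\mathfrak M_0(v)^{\rm red}\times T$ on which the scalars $\mathbb G_m$ act trivially descend to $Y_i\times T$. Let $R$ consist of the resulting pairs of classes. It contains the tangent class $2\mathcal O-\mathrm{RHom}(\mathcal E,\mathcal E)$. By Proposition 4 with $\mathfrak U=\mathfrak M_0(v)$, Lemma 5 applies.

It remains to express the $\chi(x,\bar u_k)$ through $R$. Choose $B\in D^b(S)$ with $\rho=\chi(B,v)>0$. Normalize with $a=v(B)/\rho\in N_{\mathbb Q}$, and put $\mathcal L=\det\mathrm{RHom}(B,\mathcal E)$. For $\xi\in D^b(T\times S)$, let $\beta_\xi$ be the direct image of $\mathcal E\otimes\xi$ along $S$. Then $\psi^\rho(\beta_\xi)\otimes\mathcal L^{-1}$ lies in $R$. Up to powers of $\rho$, the components of its Chern character are those of
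$$\sum_k\chi(x,\bar u_k)/k!,\qquad x=(\mathrm{ch}(\xi)(1+o))^\vee.$$
These $x$ span $V(T)$ over $\mathbb Q$. Taking $x$ of pure weight separates the terms by codimension. ∎

We write $\int_v$ for this functional.

### 5.3. Removing a spherical object

**Proposition 7.** *Let $\pm b$ be the Mukai vector of a line bundle. Suppose $v$ and $v'=v-b$ are primitive, linearly independent, and have square at least $-2$. Then $\int_v$ and $\int_{v'}$ satisfy* (R) *with $\tau=0$.*

*Proof. Step 1: choice of a wall.*

Take $Z_*\in\mathcal P^+$ corresponding to a very general positive plane in $b^\perp$. Its kernel in $N$ is $\mathbb Zb$. Choose $Z_0$ close to $Z_*$ with $Z_0(b)=\eta Z_0(v')$ and $\eta>0$. By (F1), we may assume that $\pm b$ are the only nonzero classes $\delta$ with $\delta^2\ge-2$ and $|Z_0(\delta)|\le|Z_0(b)|$. In particular, $Z_0$ is the central charge of some $\sigma_0\in\operatorname{Stab}^\dagger(S)$.

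Nearby moduli spaces of class $b$ are nonempty, so there is a $\sigma_0$-semistable object $L$ of class $b$. Each of its stable factors must have class $b$, so $L$ is stable. Let $\mathcal A$ be the category of $\sigma_0$-semistable objects of its phase.

We claim that $u(L)=b$ in $\mathrm{CH}(S)$. The only component that could obstruct this is $u_1(L)\in V_{\rm tr}(\mathrm{pt})$. It is detected by the invariant $\chi(x,u_1)$, where $T=S$ and $x$ is the transcendental projector. In a Gieseker chamber, the stable object of class $b$ is a shifted line bundle, for which $u_1=0$ by (1). Proposition 6 proves the claim.

*Step 2: two projectivizations.*

Choose a rational $\sigma$ close to $\sigma_0$ and generic for $v$ and $v'$. We require that $L$ be $\sigma$-stable and that the phases satisfy $\phi(b)<\phi(v)<\phi(v')$. Let $\mathfrak U\subset\mathfrak M_0(v)$ and $\mathfrak U'\subset\mathfrak M_0(v')$ consist of the objects whose Harder–Narasimhan phases all exceed $\phi(b)$. Proposition 4 applies to both.

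For an exact triangle $L\to E\to F\to L[1]$, we claim that the following are equivalent:

- (i) $E\in\mathfrak U$ and $L\to E$ is nonzero;
- (ii) $F\in\mathfrak U'$ and $F\to L[1]$ is nonzero.

Assume (i). Since $L$ is simple in $\mathcal A$, the object $F$ is a quotient of $E$ in $\mathcal A$. So is the last Harder–Narasimhan factor of $F$, whose phase therefore exceeds $\phi(b)$. The triangle does not split, because $\mathrm{Hom}(E,L)=0$.

Assume (ii). Then $E\in\mathcal A$. Suppose $E$ has a nonzero map to a $\sigma$-stable object $Q$ of phase at most $\phi(b)$. Since $\mathrm{Hom}(F,Q)=0$, the composite $L\to Q$ is nonzero. By stability it is an isomorphism. This splits the triangle, a contradiction. So $E\in\mathfrak U$, and $L\to E$ is injective in $\mathcal A$. This proves the claim.

Objects of $\mathfrak U$ and $\mathfrak U'$ have no nonzero maps to $L$. By Serre duality, the complexes
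$$W=\mathrm{RHom}(L,\mathcal E)\ \text{ on }\mathfrak U,\qquad W'=\mathrm{RHom}(\mathcal F,L)[1]\ \text{ on }\mathfrak U'$$
are perfect of amplitude $[0,1]$.

Let $\mathfrak P$ be the derived stack of triangles $\mathcal N\boxtimes L\to\mathcal E\to\mathcal F$ that satisfy (i) at every point, where $\mathcal N$ is a line bundle on the base. Taking cones and fibres identifies $\mathfrak P$ with both of the following:
$$\mathbb P(W)\xrightarrow{\pi}\mathfrak U,\quad \mathcal O(-1)=\mathcal N;\qquad\qquad \mathbb P(W')\xrightarrow{\pi'}\mathfrak U',\quad\mathcal O(1)=\mathcal N.$$

The determinants of $\mathcal E$ and $\mathcal F$ differ by $\mathcal N^{\operatorname{rk}L}\boxtimes\det L$. This line bundle is classified by a map to the classical Picard stack. Hence $\mathcal E$ and $\mathcal F$ define the same $\mathfrak P^{\rm red}$.

*Step 3: integration.*

The open parts of $\mathfrak P^{\rm red}$ over $\mathfrak M_\sigma(v)$ and $\mathfrak M_\sigma(v')$ are trivial $\mathbb G_m$-gerbes over projective derived schemes $Y_1$ and $Y_2$. These are zero loci in Brauer–Severi varieties over the two moduli spaces.

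The maps $\pi,\pi'$ are proper, representable and quasi-smooth, so their direct images preserve perfect complexes. Let $\beta$ be a perfect complex on $\mathfrak P^{\rm red}\times T$ on which scalars act trivially. Apply Proposition 4 to $R\pi_*\beta$ and to $R\pi'_*\beta$. We get
$$\chi_T(Y_1,\beta)=\chi_T(\mathfrak P^{\rm red},\beta)=\chi_T(Y_2,\beta).$$

The tangent classes of $Y_1$ and $Y_2$ are $\mathcal O-\mathrm{RHom}(\mathcal E,\mathcal E)+W(1)$ and $\mathcal O-\mathrm{RHom}(\mathcal F,\mathcal F)+W'(1)$. Both equal $\mathcal O-\mathrm{RHom}(\mathcal F,\mathcal E)$, so Lemma 5 applies.

Put $z=c_1(\mathcal N)$. An invariant $\varphi$ satisfies
$$\varphi(z,u(\mathcal E))=\varphi\big(0,u(\mathcal E\otimes\mathcal N^{-1})\big).$$
This is a polynomial in the Chern characters of the direct images of $\mathcal E\otimes\mathcal N^{-1}\otimes\xi$, for $\xi\in D^b(T\times S)$, and of classes from $T$. It therefore has the same integral over $Y_1$ and $Y_2$.

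We evaluate both integrals by (6). In the absence of a universal family, this can be done after pullback to a Brauer–Severi variety, which is injective on Chow groups.

On $Y_1$ we have $h=-z$ and $\mathsf c(h,W)=(-1)^{\chi(b,v)}K(z,u(\mathcal E))$. This gives the left side of (R). On $Y_2$ we have $h=z$, $\mathsf c(h,W')^{-1}=K(z,u(\mathcal F))$ and $u(\mathcal E)=u(\mathcal F)+s(z)$. This gives the right side. ∎

## 6. Proofs of the main results

### Proof of Theorem B

By Proposition 6, the statement depends only on $v$. Shifting shows that the statements for $v$ and $-v$ are equivalent.

In rank one, the Gieseker moduli space is $S^{[n]}$, with its universal ideal twisted by a line bundle on $S$. The twist is a motivic isometry, so Proposition 3 proves the theorem in rank one.

Now suppose that $b$ is as in Proposition 7, that $\chi(b,v)\ge1$, and that the theorem holds for $v'=v-b$. For an invariant $\alpha$, take
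$$\varphi=(z-\chi(a,u_1))^{\chi(b,v)-1}\alpha(u).$$
Then $\operatorname{Res}(\varphi/K)=\alpha$. Comparing Propositions 2 and 7 gives $\int_v\alpha=I_v(\alpha)$.

It remains to choose $b$. The condition $v'^2\geq-2$ follows from (5). Let $H$ be a primitive ample class, and write $v=(r,c,s)$ with $r\ge0$.

If $r\ge2$, take $b=v(\mathcal O(-mH))$ with $m\gg0$. Then $\chi(b,v)>0$, and $b,v$ are independent. For each prime $q$ dividing $r-1$, at most one residue of $m$ modulo $q$ makes $c+mH$ divisible by $q$. Avoiding these residues makes $v'$ primitive. It has rank $r-1$, so induction applies.

If $r=0$, then either $c=0$ or $\pm c$ is effective. So $\chi(\mathcal O(mH),v)=s-m\,H\cdot c$ is nonzero for some $m$. Replacing $v$ by $-v$ if necessary, we may assume it is negative. Take $b=-v(\mathcal O(mH))$. Then $\chi(b,v)>0$ and $v'$ has rank one. ∎

### Proof of Theorem A

First normalize $u$ using $a$, and $u'$ using $ga$. Every $\alpha\in\mathbb D_T(v')$ takes the same values on $gu$ and $u'$ as its invariant projection does. So Theorem B gives, for all $T$ and $\alpha$,
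$$\int_M\alpha(gu)=\int_{M'}\alpha(u').\tag{7}$$

Apply (7), with base $T\times M'$, to the polynomial $C_{2n}(-,u')\,\alpha(-)$. The left side becomes $(\gamma_g)_*\alpha(gu)$. By (3), the right side is the action of the diagonal of $M'$ on $\alpha(u')$. Therefore
$$(\gamma_g)_*\,\alpha(gu)=\alpha(u')\quad\text{in }\mathrm{CH}(T\times M').\tag{8}$$

Since $g$ is an isometry, $[\Delta_M]=C_{2n}(gu^{(1)},gu^{(2)})$. Apply (8) one factor at a time, absorbing the other factors into $T$. This shows that $\gamma_g^{\otimes2}$ carries $\Delta_M$ to $\Delta_{M'}$. In the same way, $\gamma_g^{\otimes3}$ carries the small diagonal $\Delta_{12}\Delta_{13}$ to the small diagonal.

The first identity says that $\gamma_g\circ{}^t\gamma_g=\mathrm{id}$. Exchanging the arguments of $C_k$ multiplies it by $(-1)^k$, so ${}^t\gamma_g=\gamma_{g^{-1}}$. The same argument for $g^{-1}$ now gives ${}^t\gamma_g\circ\gamma_g=\mathrm{id}$. Thus $\gamma_g$ is an isomorphism of Frobenius algebra objects.

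Equations (8) and (3) also give $C_{2n-1}(gu,u')=0$. For a class $x$ of rank $2n-2$, we have $c_{2n}(xe^\ell)=c_{2n}(x)-\ell\,c_{2n-1}(x)$. Hence $\gamma_g$ is independent of the universal classes. This proves (1).

Taking $T=S'$ in (8) gives $(\gamma_g)_*(gu)=u'$. Conversely, suppose an isomorphism $f$ of algebra objects carries $gu$ to a universal class $u''$. Then, as cycles,
$$f=(1\otimes f)_*[\Delta_M]=C_{2n}(gu,u'')=\gamma_g.$$
This proves (2). The composition rule in (3) follows from this uniqueness.

Finally, $\mathrm{ch}(T_M)=2-\sum(-1)^i\chi(gu_i,gu_j)/(i!j!)$. The map $(\gamma_g)_*$ is multiplicative on $\mathrm{CH}(M\times S')$, and it commutes with correspondences on $S'$. This proves (4). ∎

### Proof of Corollary C

(1) By Witt's theorem, some element of $O(N_{\mathbb Q})$ sends $v$ to $(1,0,1-n)$. Extend it by the identity on $V_{\rm tr}$ and apply Theorem A.

(2) The rational transcendental parts of $H^2(M)$ and $H^2(S)$ are Hodge isometric [BM, §6]. So a Hodge isometry $H^2(M,\mathbb Q)\cong H^2(M',\mathbb Q)$ identifies the transcendental parts for $S$ and $S'$. By Witt's theorem, this extends to a rational Hodge isometry of Mukai lattices sending $v$ to $v'$. Apply Lemma 1 and Theorem A.

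Conversely, an isomorphism of Frobenius algebra objects preserves $\int x^{2n}$ on $H^2$. By Fujiki's relation, it preserves the Beauville–Bogomolov form up to sign. The signature forces the sign to be positive.

(3) By Beckmann [Be, Corollary 9.6], $X$ is birational to a moduli space on $S$ of the same dimension. Apply [Ri] and (1).

(4) Both statements are known for $S^{[n]}$, by Vial [Vi] and Maulik–Neguţ [MN] respectively. Transport them by (1).

(5) Put $\mathrm{ch}(\mathcal F)=u(1-o)$ and $\mathrm{ch}(\overline{\mathcal F})=(u-v)(1-o)$. Let $R(M)\subset\mathrm{CH}(M)$ be generated by the classes $p_*(P\cdot x)$, where $P$ is a polynomial in the $\mathrm{ch}_i(\mathcal F)$ and $x\in N_{\mathbb Q}$. The conjecture states that
$$\theta\cdot\mathrm{ch}_{i_1}(\overline{\mathcal F}_1)\cdots\mathrm{ch}_{i_l}(\overline{\mathcal F}_l)=0\quad\text{in }\mathrm{CH}(M\times S^l)$$
whenever $\theta\in R(M)$ has codimension $d$ and $d+l>2n$.

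Let $\mathsf F^k(T)\subset\mathrm{CH}(M\times T)$ be spanned by the classes $\Gamma_*\alpha(\bar u)$, where $\alpha\in\mathbb D_{T'}(v)$ has degree $k$ and $\Gamma$ is a correspondence from $T'$ to $T$. Then $\mathsf F^k\cdot\mathsf F^{k'}\subset\mathsf F^{k+k'}$.

We claim that $\mathsf F^k=0$ for $k>2n$. By (3), $\alpha(\bar u)$ is the integral of $C_{2n}(-,\bar u)\,\alpha(-)$ over a second copy of $M$. Every term of this polynomial has degree at least $k$, so Theorem B proves the claim.

Every divisor class on $M$ has the form $\chi(x,\bar u_1)$ with $x\in N_{\mathbb Q}$ [BM, §6]. Hence, for any universal class $u$, the three components of $u_k$ in the decomposition of §2.1 lie in $\mathsf F^k(S)$. It follows that $\mathrm{ch}_i(\overline{\mathcal F})\in\sum_{k\ge1}\mathsf F^k(S)$. Weight is a ring grading, and $p_*$ sends weight $d$ to codimension $d$, so $\theta\in\mathsf F^d(\mathrm{pt})$.

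The product therefore lies in $\sum_{k\ge d+l}\mathsf F^k(S^l)=0$. The vanishing of the modified diagonal follows by [BFMS, Corollary 2]. ∎
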